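\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ad}{\operatorname{ad}}

\title[Strong Reduction of Foliations]{Strong Equivariant Reduction of Foliations to Canonical Singularities}
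\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an algebraic foliation in characteristic zero, of any rank and in any dimension, acquires canonical singularities and a locally free tangent sheaf on an orbifold modification. The modification is an isomorphism wherever these properties already hold, and it can be chosen equivariant. The main step is a truncated local uniformization of marked systems of vector fields. It gives local models supported on the bad locus, which we then patch.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper gives a reduction of singularities, in the strong sense of Hironaka, for algebraic foliations of arbitrary rank and ambient dimension.

Let $M$ be a quasi-projective variety over a field $k$ of characteristic zero, and put $K=k(M)$. A \emph{foliation} is a $K$-subspace $\cF\subset\operatorname{Der}_kK$ closed under brackets. An \emph{orbifold} is a smooth Deligne--Mumford stack with trivial generic stabilizer. On an orbifold $X$ with function field $K$, the tangent sheaf of $\cF$ is $T_\cF=\cF\cap T_X$.

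Suppose that $T_\cF$ has a local basis $\eta_1,\dots,\eta_r$, and let $E$ be a prime divisor over an \'etale chart of $X$. The \emph{discrepancy} $a(E)$ is the order of the pole along $E$ of $\eta_1\wedge\dots\wedge\eta_r$, as a section of $\det T_\cF$ on a model containing $E$. Put $\epsilon(E)=0$ if $E$ is invariant and $\epsilon(E)=1$ otherwise. The foliation is \emph{canonical} if $a(E)\ge0$ for all $E$, and \emph{log canonical} if $a(E)\ge-\epsilon(E)$ for all $E$. We call a point \emph{final} if it has a smooth neighbourhood where $T_\cF$ is locally free and $\cF$ is canonical. Regular points of the foliation are final.

\begin{theorem}\label{main}
For any foliation $\cF$ on $M$ there are an orbifold $X$, with coarse space projective over $M$, and a proper birational morphism $\pi:X\to M$ such that:
\begin{itemize}
\item[a)] Every point of $X$ is final.
\item[b)] The morphism $\pi$ is an isomorphism over the set of final points of $M$.
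\item[c)] Every local vector field of $M$ tangent to $\cF$ lifts to $X$.
\end{itemize}
If an algebraic group acts on $M$ and preserves $\cF$, then $\pi$ can be chosen equivariant.
\end{theorem}

Cano and Fern\'andez-Duque \cite{CF} uniformize a codimension one foliation at the center of one $k$-rational valuation of rank one. In Theorem \ref{main} the codimension is arbitrary and a single model serves for all valuations. The set in b) is the largest possible one.

Global reduction was obtained by Seidenberg \cite{Sei} for surfaces. For threefolds it is due to Cano \cite{Can} in codimension one, and to Panazzolo \cite{Pan} and McQuillan--Panazzolo \cite{MP} in rank one; see also \cite{CRS}. In higher dimension, Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW} treat Darboux integrable foliations. Belotto da Silva and Spicer \cite{BS} reach log canonical locally free models for pull-backs of foliations which already have one, or which live in dimension at most three. The general problem is discussed in \cite{CS}.

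Orbifolds cannot be avoided, by the three-dimensional example of Sanz and Sancho \cite[\S1.4]{Pan}. In codimension one our final points are formally pre-simple (Remark \ref{presimple}). The further passage to simple points on a smooth variety, as in \cite{CF,FD}, is particular to that case and is not treated here. We also do not claim functoriality for all smooth morphisms.

We work with a linear description of the singularities. Let $\cL\subset T_X$ be locally free and involutive, and let $x$ be a geometric point. The kernel $\fg_x$ of $\cL(x)\to T_xX$ is the \emph{isotropy} Lie algebra. It acts on the cokernel $N_x$, and an element of $\fg_x$ is called \emph{nilpotent} if it acts nilpotently. We say that $\cL$ is \emph{toral} at $x$ if zero is the only nilpotent element. This is the condition by which \cite{BS} characterizes log canonical locally free foliations; see also \cite{Bon}. On the way to Theorem \ref{main} we obtain a logarithmic statement, valid for flags.

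\begin{theorem}\label{logmain}
Let $\cF_1\subset\dots\subset\cF_m$ be foliations whose tangent sheaves are toral on a dense smooth open set $U\subset M$. There is a proper morphism $X\to M$ from an orbifold, which is an isomorphism over $U$, such that $D=X\setminus U$ is a simple normal crossings divisor and all the sheaves $\cF_i\cap T_X(-\log D)$ are toral.
\end{theorem}

The proof has three parts. Sections \ref{s:marked} and \ref{s:control} uniformize finite lists of functions and vector fields marked with rational numbers, in the spirit of Hironaka's idealistic exponents. As in \cite{CF}, the statement is truncated at a value $\gamma$, and the danger is an accumulation of values below $\gamma$. A hypersurface of maximal contact need not be available. We show instead that an accumulation would allow us to lower the largest weight of the admissible centers, after this weight has been chosen minimal.

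Section \ref{s:lu} removes the nilpotent elements of the isotropy along a valuation, by dividing a vector field tangent to $\cF$ as much as possible. This field is first normalized by traces, which play the role of a Tschirnhausen transformation.

Section \ref{s:global} patches the local models and removes the divisors of negative discrepancy. The patching uses the transversality theorem of \cite{ABTW}, applied to a graph as in \cite{ABTW,BS}. Its equivariance ensures that work on one open set does not spoil the others.

\section{Models and Equivariant Transformations}
\subsection{Transformations}
Our stacks are quotients $X=[\tilde X/\mathbb T]$ of a variety by a split torus with finite stabilizers. \emph{Homogeneous} means semi-invariant under $\mathbb T$. We present blow-ups as in \cite{Wlo}. Let $\cO_X=I_0\supset I_1\supset\cdots$ be nonzero ideals such that $\cO_{\tilde X}[s]+\sum I_ds^{-d}$ is a finitely generated algebra. Remove from its spectrum the common zeros of the $I_ds^{-d}$, $d>0$, and call the result $\tilde X'$. The \emph{blow-up} of the filtration is $X'=[\tilde X'/\mathbb T\times\mathbb G_m]$. Ordinary and weighted blow-ups are particular cases.

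A \emph{transformation} is a finite composition of blow-ups, and a \emph{model} is the result of a transformation of $M$. A transformation is \emph{trivial} over an open set if all the ideals involved are unit ideals over it.

The function field of $\tilde X$ has the form $K(s_1,\dots,s_n)$. A valuation $\nu$ of $K/k$ centered on $M$ extends to it as a monomial valuation in the $s_i$, with $\nu(s)=\min\nu(I_d)/d$ at each step. Its center is the generic point of a $\mathbb T$-stable subvariety. A vector field of $X$ tangent to the divisors $s_i=0$ has a unique lift to $\tilde X$ which kills the $s_i$. We use this lift unless we say otherwise.

\subsection{Equivariance}
Let $\cA\subset T_X$ be coherent. If $\cA$ preserves the $I_d$, it lifts to $X'$, and we keep the name $\cA$ for the sheaf generated by the lifts. A composition of such blow-ups is \emph{$\cA$-equivariant}. We use three standard facts.
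\begin{itemize}
\item[T1.] One can resolve $X$, principalize an ideal, or give a divisor simple normal crossings. The transformation is trivial, respectively, where $X$ is smooth, the ideal is the unit ideal, or the divisor is smooth. These procedures are functorial for regular morphisms \cite{Tem}. Applying this to $\exp(t\alpha):\cO\to\cO[[t]]$, they are equivariant for every local vector field $\alpha$ preserving the data.
\item[T2.] An equivariant transformation of an open substack extends to an equivariant transformation of $X$. At each step, take the largest extensions of finitely many $I_d$ generating the filtration. Each center is replaced by its closure.
\item[T3.] If a vector field acts on a coherent module with the Leibniz rule, it preserves the Fitting ideals. Principalizing the first nonzero one, any coherent involutive $\cL\subset T_X$ generates a locally free sheaf after an equivariant transformation.
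\end{itemize}
A \emph{symmetry sheaf} of $\cF$, or of a sheaf $\cL$, is a coherent involutive subsheaf of $T_X$ generated \'etale locally by fields $\alpha$ with $[\alpha,\cF]\subset\cF$, respectively $[\alpha,\cL]\subset\cL$. For example, $T_\cF$ is a symmetry sheaf of $\cF$.

\begin{lemma}\label{invval}
Let $\cA$ be coherent, involutive and tangent to the divisors $s_i=0$. For $f$ regular at the center of $\nu$, let $\nu_\cA(f)$ be the value of the smallest $\cA$-invariant ideal containing $f$. Then $\nu_\cA$ is a valuation and $\nu_\cA(\alpha f)\ge\nu_\cA(f)$ for $\alpha\in\cA$. On any $\cA$-equivariant transform of $X$, its center is the generic point of the smallest invariant closed set containing the center of $\nu$.
\end{lemma}
\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be homogeneous generators. The map
\[
f\mapsto\exp(t_1\alpha_1)\cdots\exp(t_n\alpha_n)f
\]
is a ring homomorphism. By involutivity, the coefficients of the image of $f$ generate the ideal in question. Gauss's lemma shows that $\nu_\cA$ is a valuation. The same formula holds on equivariant transforms, and the other assertions follow from the definition.
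\end{proof}

\begin{remark}\label{flow}
Suppose that $\cA$ is a symmetry sheaf of a locally free $\cL$. A constructible property of the representation $(\fg_x,N_x)$ holds at the center of $\nu$ if and only if it holds at the center of $\nu_\cA$. Indeed, the formal flow of a symmetry identifies this representation at a point with the one at the generic point of its trajectory. Hence, inside an invariant closed set, the locus where the property holds and the locus where it fails have invariant closures.
\end{remark}

\section{Toral Sheaves of Vector Fields}
\subsection{Stability Properties}
Let $\cL\subset T_X$ be locally free and involutive. If $\fg_x$ is solvable, Lie's theorem shows that its nilpotent elements form an ideal $\fn_x\supset[\fg_x,\fg_x]$. At a toral point there is no Levi factor, so $\fg_x$ is abelian. The pair $(\fg_x,N_x)$ is additive for products. It is unchanged by inverse image under a smooth morphism and by restriction to a transverse subvariety.

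Near $x$ there are functions $z_i$ and an \emph{adapted basis} $\partial_i,\theta_j$ of $\cL$, with
\[
\partial_iz_l=\delta_{il},\qquad\theta_jz_l=0,\qquad\theta_j(x)=0 .
\]
An element of $\fg_x$ is represented by a constant combination $\theta$ of the $\theta_j$. The eigenvalues of $\theta$ on $T_xX$ are those on $N_x$, together with zeros. Since $[\theta,\cL]$ lies in the span of the $\theta_j$, the operator $\ad\theta$ is nilpotent on $\cL(x)$ when $x$ is toral.

\begin{lemma}\label{toral}
The following properties hold; 2) and 3) hold formally as well.
\begin{itemize}
\item[1)] The toral locus is open.
\item[2)] Let $X'\to X$ be dominant, with $X'$ smooth, and assume that $\cL$ lifts to $X'$, linearly and compatibly with brackets. If $\cL$ is toral, the lifted sheaf is toral, and $\fg_{x'}\subset\fg_x$ for $x'$ above $x$.
\item[3)] Let $f_1,\dots,f_n$ be rational functions such that $\eta\mapsto(\eta f_i/f_i)$ is a surjection $\cL\to\cO^n$, with kernel $\cL^0$. The isotropy algebras of $\cL$ and $\cL^0$ have the same nilpotent elements, and one is solvable if and only if the other is.
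\item[4)] If $\cL$ is toral, tangent to a divisor $D$ and equal to $T_\cF$ outside $D$, then $\cL=\cF\cap T_X(-\log D)$.
\end{itemize}
\end{lemma}
\begin{proof}
1) At a point $y$ near a toral point $x$, a nilpotent element is given by some $\theta=\sum c_j\theta_j$ vanishing at $y$. Its characteristic polynomial on $T_yX$ divides $t^{\dim X}$ times that of $\ad\theta$ on $\cL(y)$. This is a closed condition on $y$ and on the projective point $[c]$, and it has no solution with $y=x$.

2) The inclusion is clear. If $\theta$ is nilpotent on $N_{x'}$, it is nilpotent on $T_{x'}X'$, because $\ad\theta$ is nilpotent on $\cL(x)$. The map $\widehat\cO_x\to\widehat\cO_{x'}$ is injective, since its Jacobian matrix has maximal generic rank. Hence $\theta$ has no nonzero eigenvalue at $x$, and $\theta=0$.

3) We may assume $n=1$. If $\theta f=gf$ and $\theta$ has nilpotent linear part, the initial forms give $g(x)=0$. So nilpotent elements lie in $\cL^0(x)$. Take $\eta$ with $\eta f=f$. Then $[\cL^0,\eta]\subset\cL^0$, so $\fg^0_x$ acts trivially on the kernel of $N^0_x\to N_x$. Finally $[\fg_x,\fg_x]\subset\fg^0_x$.

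4) Both sheaves are reflexive, so we compare them at the generic point of a component $u=0$ of $D$. If they differ, a member of a basis of $\cL$ lies in $uT_X(-\log D)$. It vanishes and has nilpotent linear part at a general point of $u=0$, which is impossible.
\end{proof}

By 3), applied to the $s_i$, we can read $\fn_x$, solvability and torality on $\tilde X$, using the lifts which kill the $s_i$.

\subsection{Aligned Blow-ups}
Let $\cG\subset T_V(-\log D)$ be coherent and involutive, where $V$ is a smooth variety and $D$ has simple normal crossings. A weighted center is \emph{aligned} if its parameters split formally into two lists $x_i$ and $y_j$, where the filtration defined by the weighted $y_j$ is $\cG$-invariant and there are $\partial_i\in\cG$ with $\partial_ix_l=\delta_{il}$. The \emph{strict transform} of $\cG$ is obtained by saturating along the exceptional divisor in the new logarithmic tangent sheaf. A subvariety is \emph{transverse} where it is smooth and $\cG$ maps onto its normal bundle.

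\begin{proposition}[{\cite[\S1.2 and \S1.4]{ABTW}}]\label{abtw}
Any nonzero ideal becomes invertible after a sequence of aligned weighted blow-ups. Any generically transverse subvariety has an everywhere transverse strict transform after such a sequence, which does not modify the transverse locus. The sequences are functorial for smooth morphisms, and equivariant for group actions and vector fields preserving the data.
\end{proposition}

The next two statements are close to results of \cite{BS}.

\begin{lemma}\label{aligned}
If $\cG$ is toral, its strict transform by an aligned blow-up is toral and is contained in the pull-back of $\cG$.
\end{lemma}
\begin{proof}
Let $\cG^0$ consist of the fields killing the $x_i$. Its lift is toral by Lemma \ref{toral}, 3) and 2). If $x_i=s^{w_i}x_i'$, the fields $s^{w_i}\partial_i$ also lift, and $s^{w_i}\partial_ix'_l=\delta_{il}$. Together with $\cG^0$ they span an involutive sheaf, which is toral by 3). By the proof of 4) it is saturated along the exceptional divisor.
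\end{proof}

For a prime divisor $E$ over $X$, let $\cL_E$ be the module of fields in $\cF$ that are regular and tangent to $E$ at its generic point.

\begin{corollary}\label{lc}
If $D$ has simple normal crossings and $\cL=\cF\cap T_X(-\log D)$ is toral, then $\cL_E\subset\cL\otimes\cO_E$ for every $E$.
\end{corollary}
\begin{proof}
By Proposition \ref{abtw}, the divisor $E$ appears after aligned blow-ups, possibly with ramification. Ramification does not affect logarithmic fields. Apply Lemmas \ref{aligned} and \ref{toral}, 4).
\end{proof}

\begin{remark}\label{presimple}
Let $\cL$ be toral of codimension one, and restrict it to a transversal of minimal dimension $\tau$. The weights of $\fg_x$ on the $\tau$ coordinates satisfy exactly one linear relation. The completion of $\cL$ is generated by fields commuting with the semisimple part of a generic $\theta$, so each of their monomials $y^p\partial/\partial y_i$ gives a relation among the weights. Once the linear parts are triangular, the case $p_i=0$ occurs for at most one index $i$. Hence the weights of the invariant coordinate hyperplanes span $\fg_x^*$, and $\cL$ is a subbundle of the corresponding logarithmic tangent sheaf. So $\cF$ is given by a logarithmic form with a unit coefficient. It is pre-simple in the sense of \cite{CF} with respect to this formal divisor.
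\end{remark}

\section{Truncated Local Uniformization of Marked Systems}\label{s:marked}
\subsection{Marked Systems and their Transforms}
A \emph{local model} is a pair $(\cO,v)$. Here $(\cO,\fm,\kappa)$ is the local ring of a smooth affine variety with a split torus action, at the generic point of a stable subvariety. The map $v:\cO\to[0,\infty]$ is a semivaluation, positive exactly on $\fm$, and the value of a regular function is the least value of its homogeneous components. Since $\cO/\fm^n$ has finite length, $v$ takes finitely many values below any real number. It extends to $R=\widehat\cO$.

A \emph{weighting} is a monomial valuation $w$ of $R$, given by regular parameters $y_i$ with real weights $w_i\ge0$. An operator $P$ has \emph{$w$-degree at least $a$} if $w(Pf)\ge w(f)+a$ for all $f$.

A \emph{marked system} $\cS$ is a finite list of \emph{letters} $(P,a)$, where $a\in\QQ$ and $P$ is a homogeneous $k$-derivation, or a homogeneous function acting by multiplication. Let $b\in[0,\infty]$. A weighting is \emph{$b$-admissible} if all $w_i\le b$ and each letter $(P,a)$ has $w$-degree at least $a$. The system is \emph{$b$-singular} if such a weighting exists.

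A \emph{center} is a weighting with rational weights whose parameters of positive weight are homogeneous elements of $\cO$. Its \emph{length} is
\[
\lambda=\min\{v(y_i)/w_i;\ w_i>0\}\in(0,\infty].
\]
If $\lambda<\infty$, take a common denominator $\ell$ of the weights and the marks. Extend $v$ monomially by $v(s)=\lambda/\ell$, and localize $\cO[s,y_i/s^{\ell w_i}]$ at its center. We get a local model $\cO'$. We have $\dim\cO'\le\dim\cO$, because some $y_i/s^{\ell w_i}$ is a unit whose residue is transcendental over $\kappa$. The \emph{transform} of $\cS$ has the letters $(s^{-\ell a}P,a)$, where derivations are extended so as to kill $s$. They are regular if the center is admissible.

A \emph{$b$-sequence} is a finite sequence of blow-ups of $b$-admissible centers. It may end with a center of infinite length, which is not blown up. Its length is the sum of the lengths of its centers. If this is finite, it equals $v(G)$, where $G=\prod s_i^{\ell_i}$, and the last letters are $(G^{-a}P,a)$. By adding a letter $(0,1/N)$ we can require all the $\ell_i$ to be multiples of $N$; we do so without further mention.

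\begin{theorem}\label{marked}
Let $\cS$ be a marked system, $b\in\QQ_{\ge0}\cup\{\infty\}$ and $\gamma\in\mathbb R$. There is a $b$-sequence which has length greater than $\gamma$, or whose last transform is not $b$-singular.
\end{theorem}

\subsection{Words and Admissible Weightings}
Fix a real $b\ge0$. A \emph{word} is a composition of letters, of arbitrary derivations marked $-b$, and of elements of $\cO$ marked $0$. Its \emph{degree} is the sum of the marks. Let $\cW^a$ be the additive span of the words of degree at least $a$.

The following lemma adapts the construction of privileged coordinates in sub-Riemannian geometry; see \cite{Bel,LM}.

\begin{lemma}\label{words}
The system is $b$-singular if and only if $\cW^a(1)\subset\fm$ for all $a>0$. In this case there are a $b$-admissible weighting $w$ and derivations $\zeta_1,\dots,\zeta_e$, where $e=\dim\cO$, such that
\begin{equation}\label{order}
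w(f)=\min\Big\{\sum\alpha_iw_i;\ \zeta_1^{\alpha_1}\cdots\zeta_e^{\alpha_e}f\text{ is a unit}\Big\}.
\end{equation}
If $b$ and the marks lie in $\frac1N\ZZ$, so do the $w_i$, and we can take $\zeta_i\in\cW^{-w_i}$.
\end{lemma}
\begin{proof}
For a $b$-admissible weighting, every derivation has degree at least $-b$. So the condition is necessary. Assume that it holds.

Let $\cD^a$ be the intersection, over $a'<a$, of the $R$-modules generated by the derivations in $\cW^{a'}$. Then $[\cD^a,\cD^{a'}]\subset\cD^{a+a'}$, and $\cD^a(R)\subset\fm R$ for $a>0$. The images of the $\cD^a$ in $(\fm/\fm^2)^*$ form a decreasing filtration, which is left continuous by Chevalley's lemma. Choose a basis adapted to it, given by elements $\zeta_i\in\cD^{-w_i}$ with $0\le w_i\le b$. The Taylor map
\[
R\to\kappa[[t]],\qquad f\mapsto\sum_\alpha\overline{\zeta^\alpha f}\,t^\alpha/\alpha!
\]
is a ring homomorphism, bijective on residue fields and cotangent spaces. It is therefore an isomorphism, and \eqref{order} defines a weighting.

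We claim that $\eta_1\cdots\eta_nf\in\fm R$ whenever $\eta_j\in\cD^{a_j}$ and $\sum a_j>-w(f)$. This is clear for $n=0$. By induction on $n$, the residue does not depend on the order of the factors. It vanishes if $a_1>0$. If $a_1\le0$, write $\eta_1=\sum c_i\zeta_i+\eta'$, where $-w_i\ge a_1$ in the sum and $\eta'$ preserves $\fm R$. The term with $\eta'$ contributes nothing, since $\eta_2\cdots\eta_nf\in\fm R$ by induction. Treating each factor in this way, we are left with terms $\zeta^\alpha f$ where $\sum\alpha_iw_i<w(f)$. This proves the claim.

By the claim, the elements of $\cD^a$ have $w$-degree at least $a$. For a function letter $(g,a)$ and $\sum\alpha_iw_i<a$, the element $\zeta^\alpha g$ is a limit of elements of $\cW^{a'}(1)$ with $a'>0$. Hence $w(g)\ge a$. The last assertion is clear from the construction.
\end{proof}

\subsection{The Critical Bound}
The \emph{critical bound} of an $\infty$-singular system is the infimum of the $b$ for which it is $b$-singular.

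\begin{lemma}\label{acc}
The critical bound is attained and is rational. The critical bounds of the $\infty$-singular transforms of a given system have a maximum.
\end{lemma}
\begin{proof}
A word of positive degree keeps a positive degree when $b$ is slightly increased. So the infimum is attained, by Lemma \ref{words}.

Fix parameters $y_i$ of a weighting which attains it. In these parameters, admissibility means that
\[
w(g)\ge a,\qquad w(\eta R)\ge a,\qquad w(\eta y_i)\ge a+w_i
\]
for the function letters $(g,a)$ and the derivation letters $(\eta,a)$. These conditions depend only on the smallest monomial ideals containing $g$, $\eta R$ and $\eta y_i$. They define a rational polyhedron of weights, so the bound is rational.

Any infinite sequence of monomial ideals in a fixed number of variables has an infinite non-increasing subsequence \cite{Mac}. The transforms have the same marks and bounded dimension. Hence, in any infinite sequence of them, the optimal weights of some member are admissible for a later one. So the bounds cannot increase strictly.
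\end{proof}

\section{Control by the Critical Bound}\label{s:control}
We prove Theorem \ref{marked} by induction on $\dim\cO$. In dimension zero the only weighting is the zero one, a center of infinite length, so there is nothing to prove.

\subsection{Contact Pairs}
Let $b$ be rational. A \emph{contact pair} of degree $d\in\QQ_{\ge0}$ consists of $x\in\fm\cap\cW^d(1)$ and a derivation $\zeta\in\cW^{-d}$ such that $\zeta x$ is a unit.

\begin{proposition}\label{pair}
Theorem \ref{marked} holds for systems having a contact pair.
\end{proposition}
\begin{proof}
The modules involved are stable under the torus. So we may take $x,\zeta$ homogeneous, with $\zeta x=1$. Add $(x,d)$ and $(\zeta,-d)$ to $\cS$. This changes the $b$-admissible weightings neither of $\cS$ nor of its transforms. We may assume that $\cS$ is $b$-singular, and then $d\le b$.

\emph{Case $d>0$.} Put $\cO_H=\cO/(x)$. The homomorphism $\rho=\sum(-x)^n\zeta^n/n!$ identifies the $x$-adic completion of $\cO$ with $\cO_H[[x]]$, and $\zeta$ with $\partial/\partial x$. We give $\cO_H$ the semivaluation $v\circ\rho$. Expand the letters of mark $a$ as
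\[
g=\sum x^ng_n,\qquad\eta=\sum x^n\Big(\eta_n+h_n\frac\partial{\partial x}\Big).
\]
Let $\cS_H$ consist of the letters $(g_n,a-nd)$, $(\eta_n,a-nd)$ and $(h_n,a+d-nd)$. We omit those with mark at most $-b$, which impose no condition. Thus $\cS_H$ is finite.

If $\cS$ is $b$-singular, so is $\cS_H$. Indeed, $\rho$ has nonnegative degree for an admissible $w$. The formula $\eta_nf=\rho\zeta^n\eta f/n!$ for $f\in\cO_H$, and the analogous ones for $g_n$ and $h_n$, show that every word of $\cS_H$ has $w$-degree at least its degree. So Lemma \ref{words} applies.

Conversely, take a $b$-admissible center of $\cS_H$, with parameters $y_i$ and length $\lambda_H$. Give $x$ the weight $d$. The resulting weighting of $R$ is $b$-admissible for $\cS$. It is a center, because truncating the series $\rho(y_i)$ at an order greater than $b/d$ does not change it. Its length is $\min\{v(x)/d,\lambda_H\}$.

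If $v(x)/d\le\lambda_H$, either this length is infinite or the transform of the letter $(x,d)$ is a unit, and we are done. Otherwise the transform $x'$ lies in $\fm'$. Then $\cO'/(x')$, with its semivaluation, is the blow-up of $\cO_H$. The expansions above show that passing to $\cS_H$ commutes with the transform. So we can lift, step by step, the sequence given by induction for $\cS_H$.

\emph{Case $d=0$.} Put $v^\zeta(f)=\min_nv(\zeta^nf)$. This is a semivaluation. Its center $\fp$ is the largest $\zeta$-stable ideal in $\fm$, and $\fp\ne\fm$. The ideals $\cW^a(1)$ are $\zeta$-stable and commute with localization. So a system containing $(\zeta,0)$ which is $b$-singular at $\fm$ is $b$-singular at $\fp$.

We show that a $b$-admissible center of $(\cO_\fp,v^\zeta)$ is a center of $\cO$. The ideals $F^a=\{w\ge a\}$ of $\cO$ are homogeneous and $\zeta$-stable. Put $\fq=F^{>0}$. By T3, a finite $\cO/\fq$-module with an action of $\zeta$ is free as soon as it is free at $\fp$. Applied to the K\"ahler differentials, this shows that $\cO/\fq$ is regular. It also applies to the modules
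\[
F^a\Big/\Big(F^{>a}+\sum_{0<c<a}F^cF^{a-c}\Big),\qquad a>0.
\]
Lift homogeneous bases of them to elements $y_i$. Since $F^a\subset\fq^n$ for $a>nb$, Krull's theorem shows that the $y_i$ generate the filtration. Their number is the height of $\fq$, so they are part of a regular system of parameters.

The length $\inf v(F^a)/a$ is the same for $v$ and $v^\zeta$, and forming $v^\zeta$ commutes with the blow-up. So the sequence given by induction for $\cO_\fp$ extends to $\cO$ and has the required property.
\end{proof}

\subsection{Consequences of an Accumulation of Values}
Suppose that Theorem \ref{marked} fails. By Lemma \ref{acc}, replace $\cS$ by a transform, under a sequence allowed in the statement, whose critical bound is as large as possible. From now on $b$ denotes this bound. Then:
\begin{itemize}
\item[$(*)$] Every $b$-sequence has length at most $\gamma$. Its last transform is $b$-singular and, by Proposition \ref{pair}, has no contact pair.
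\end{itemize}
We have $b>0$, since the zero weighting has infinite length. We shall contradict the minimality of $b$.

Let $N$ be a common denominator of $b$ and the marks. For each transform, let $w$ be the weighting of Lemma \ref{words}. Its weights are positive, as there is no contact pair of degree zero.

\begin{lemma}\label{nilp}
Let $Q=P_+P_-$, where $P_+\in\cW^d$, $P_-\in\cW^{-d}$ and $0<d\in\frac1N\ZZ$. Then $w(Q^nf)\to\infty$ for every $f\in\cO$.
\end{lemma}
\begin{proof}
Take a homogeneous $f\ne0$ and put $a=w(f)$. Suppose $a>0$, and choose $\alpha$ realizing \eqref{order}. Write $\zeta^\alpha f=\zeta_ix$, where $\zeta_i$ is the leftmost factor. Then $(x,\zeta_i)$ is a contact pair for $\cS\cup\{(f,a)\}$. By Proposition \ref{pair} and $(*)$, there is a nonempty $b$-sequence after which this larger system is not $b$-singular. Thus the new weight of $f/G^a$ is less than $a$.

Repeat with $f/G^a$. The weights lie in $\frac1N\ZZ$, so we reach a model $\cO'$ where $f$ is a unit times a monomial $S$ in the new variables $s_i$. Moreover
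\begin{equation}\label{izumi}
v(f)=v(S)\le\gamma\,w(f).
\end{equation}
Let $G$ be the monomial of the whole sequence. The operator $G^dP_-$ preserves $\cO'$ and commutes with $S$, so $P_-f\in SG^{-d}\cO'$. Perform a further nonempty $b$-sequence $\cO'\to\cO''$, with monomial $G_1$; the first paragraph provides one. Then $P_+\cO''\subset(GG_1)^d\cO''$. Hence $Qf\in SG_1^d\cO''$ and $v(Qf)>v(f)$.

This inequality and \eqref{izumi} extend to every nonzero $f\in\cO$, by decomposing a numerator into homogeneous components and absorbing the denominator into $P_-$. Since $v$ has finitely many values below any bound, $v(Q^nf)\to\infty$. We conclude by \eqref{izumi}.
\end{proof}

\subsection{Lowering the Critical Bound}
Let $A=\operatorname{gr}_w\cO$. It is a polynomial ring over $\kappa$ with weights in $(0,b]$. A word of degree $a$ induces an operator of degree $a$ on $A$. By a \emph{module} we mean a graded $\kappa$-subspace stable under all these operators.

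If $g\in\cW^a(1)$ and $a>0$, then $w(g)>a$; otherwise \eqref{order} would give a contact pair. Hence $\kappa$ is a module and the function letters of positive mark act as zero. So being a module means being stable under finitely many derivations, namely those induced by the letters and by a basis of $\operatorname{Der}_k\cO$.

\begin{lemma}\label{finite}
Operators of negative degree kill every simple subquotient of $A$. Moreover, $A$ is a union of modules of finite dimension over $\kappa$.
\end{lemma}
\begin{proof}
Suppose that $P_-f\ne0$ for a homogeneous $f$ in a simple subquotient. Then $P_+P_-f=f$ for some $P_+$ of opposite degree. This contradicts Lemma \ref{nilp}.

Next, any graded $\kappa$-subalgebra $B$ stable under the $\zeta_i$ is generated in degrees at most $b$. Indeed, by \eqref{order} the only stable graded ideals of $A$ are $0$ and $A$. By T3, the submodule $A\,dB$ is therefore a direct summand of $\Omega_{A/\kappa}$. It has a basis $dy_1,\dots,dy_n$ with $y_i\in B$ homogeneous. The $y_i$ are part of a system of coordinates, and $B=\kappa[y_1,\dots,y_n]$.

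Now let $B$ be the sum of all finite-dimensional modules. It is a subalgebra by the Leibniz rule. Suppose $B\ne A$. Let $f$ represent an element of least degree in a nonzero submodule of $A/B$. Then $\zeta_if\in B$ for all $i$, so $B[f]$ is stable under the $\zeta_i$ and $\deg f\le b$. Thus every nonzero submodule meets the finite-dimensional space $(A/B)_{\le b}$, and there is a simple submodule.

This simple submodule is killed by the $\zeta_i$. By the same argument it lies in degrees at most $b$. Lift a basis of it to $f_1,\dots,f_n$. The finitely many derivations above send the $f_j$ into $\sum\kappa f_i+V$, for some finite-dimensional module $V$. This sum is a finite-dimensional module not contained in $B$, a contradiction.
\end{proof}

Take a finite-dimensional module containing $A_{\le b}$, with a composition series $\kappa=V_0\subset V_1\subset\dots\subset V_n$. For homogeneous $f\in A$, let $\delta(f)$ be the least $j$ such that $f$ lies in the span of the products $V_{j_1}\cdots V_{j_t}$ with $\sum j_i\le j$. Then
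\[
\delta(fg)\le\delta(f)+\delta(g),\qquad\delta(f)\le nN\deg f .
\]
Our finitely many derivations do not increase $\delta$. By Lemma \ref{finite}, those of negative degree lower it by at least one.

Identify $R$ with the completion of $A$. For $f=\sum f_a$ and small $\varepsilon>0$, put
\[
w_\varepsilon(f)=\min_a\{a-\varepsilon\delta(f_a)\}\ \ge\ (1-\varepsilon nN)\,w(f).
\]
This function is nonnegative, vanishes on units, and satisfies $w_\varepsilon(fg)\ge w_\varepsilon(f)+w_\varepsilon(g)$. A function letter of mark $a>0$ has $w\ge a+1/N$, hence $w_\varepsilon\ge a$.

Consider a derivation letter of mark $a$, or a member of the basis of $\operatorname{Der}_k\cO$ with $a=-b$. Apart from its initial form, it has components of degree $a+c$ with $c\ge1/N$. Such a component increases $\delta$ by at most $Cc$, with $C$ independent of $c$: check this on $V_n$ and use the Leibniz rule. So for small $\varepsilon$ these components have $w_\varepsilon$-degree at least $a+\varepsilon$.

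It follows that each letter has $w_\varepsilon$-degree at least its mark, and each derivation has $w_\varepsilon$-degree at least $-b+\varepsilon$. By Lemma \ref{words}, the system is $(b-\varepsilon)$-singular. This contradiction proves Theorem \ref{marked}.

\section{Local Uniformization of Foliations}\label{s:lu}
Fix a dense smooth open set $U\subset M$ where $T_\cF$ is toral. In this section all transformations are trivial over $U$, and $D$ is the complement of $U$. By T1 we start from a smooth model $X_0$ where $D$ is a divisor. Fix a symmetry sheaf $\cA_0$ of $\cF$ on $X_0$, tangent to $D$. On a smooth model put
\[
\cL_X=\cF\cap T_X(-\log D).
\]
A point is \emph{good} if $\cL_X$ is locally free and toral there. By Lemma \ref{toral}, goodness is open and is preserved by $\cL_X$-equivariant transformations with smooth source.

\begin{theorem}\label{lu}
For every valuation $\nu$ of $K/k$ centered on $M$, there is an $\cA_0$-equivariant transformation $X\to X_0$, trivial over $U$ and with $X$ smooth, such that the center of $\nu$ is good.
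\end{theorem}

We use induction on the rank of $\nu$, the trivial valuation being centered in $U$. Let $\Gamma_1$ be the smallest nonzero convex subgroup of the divisible hull of the value group, and embed it in $\mathbb R$. We may assume that the center of $\nu$ modulo $\Gamma_1$ is good. Principalize the ideal of the bad locus, and let $\Sigma\subset D$ be the resulting divisor. We keep this name for its inverse images, and we may assume that it contains the center of $\nu$. All further transformations will be $\cA_0$-equivariant and trivial outside $\Sigma$.

\subsection{Prepared States}
A \emph{state} is a triple $(X,\cL,\cA)$, where:
\begin{itemize}
\item $X$ is a smooth model obtained by such a transformation.
\item $\cL\subset\cL_X$ is locally free, involutive, and equal to $\cL_X$ outside $\Sigma$.
\item $\cA\supset\cA_0+\cL$ is a symmetry sheaf of $\cL$ tangent to $D$.
\end{itemize}
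Put $\mu=\nu_\cA$. Let $x\in\Sigma$ be its center on $\tilde X$, and let $\xi\notin\Sigma$ be the center of $\mu$ modulo $\Gamma_1$. For $f\in\cO_\xi$, put $v(f)=\mu(f)$ if $f$ is a unit and $v(f)=\infty$ otherwise. Then $(\cO_x,v)$ is a local model.

Each homogeneous unit $f$ of $\cO_\xi$ gives a linear form $\eta\mapsto\overline{\eta f/f}$ on $\cL(x)$, with values in the residue field of $\mu$. The state is \emph{prepared} if there is a maximal independent family of these forms, given by $f_1,\dots,f_n$ whose divisors near $x$ are supported on $\Sigma$. Then Lemma \ref{toral}, 3) applies. The homogeneous sections $\eta$ of the kernel $\cL^0$ satisfy
\begin{equation}\label{small}
v(\eta f)>v(f)\quad\text{for every homogeneous unit $f$ of $\cO_\xi$},
\end{equation}
and they preserve the ideal of $\xi$. In particular they vanish at $x$. These properties persist at the centers of $\mu$ on all $\cA$-equivariant transforms.

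\begin{lemma}\label{prepare}
Let $X$ be a smooth model as above, with a symmetry sheaf $\cA\supset\cA_0$ of $\cF$ tangent to $D$. After an $(\cA+\cL_X)$-equivariant transformation, the sheaves generated by $\cL_X$ and $\cA+\cL_X$ form a prepared state.
\end{lemma}
\begin{proof}
We get a state by T3. Choose a maximal independent family $f_i$, and write each $f_i$ as a quotient of homogeneous elements $u\in\cO_x$ of finite value. For each $u$, let $I$ be the smallest invariant ideal containing it, extended to $X$ as in T2. Principalize $I+I_\Sigma^N$, where $Nv(I_\Sigma)>v(u)$. Since $\mu(I)=\mu(u)$, the element $u$ generates this ideal at the new center. So its divisor is supported on $\Sigma$.
\end{proof}

\subsection{Solvability of the Isotropy}
Fix a prepared state. The residues at $\xi$ of homogeneous functions generate a Laurent polynomial ring over its part $L$ of degree zero, which is a valued field. Let $\KK$ be the completed algebraic closure of $L$. Choose an $L$-homomorphism from this ring to $\KK$ which preserves the values of homogeneous elements. It defines a point $p$ of $\tilde X$ over the valuation ring $\KK^\circ$. Such a point can be lifted in the same way to each later model.

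Fix a coefficient field $k'\subset\KK^\circ$. Let $R$ be the complete local ring of $\tilde X_{k'}$ at the reduction of $p$, which is a geometric point over the center of $\mu$ in $X$. Evaluation at $p$ extends to $R\to\KK^\circ$.

\begin{lemma}\label{prime}
There is an $\cL^0$-invariant prime ideal $\fP\subset R$, whose elements vanish at $p$, with the following property. For every $k'$-linear combination $\theta$ of a homogeneous basis of $\cL^0$, the eigenfunctions of the semisimple part of $\theta$ with nonzero eigenvalue lie in $\fP$. The same holds on every smooth $\cA$-equivariant transform. Moreover, $\fg_x$ is solvable.
\end{lemma}
\begin{proof}
Let $J_n$ be the ideal generated by the images of $R$ under products of $n$ members of the basis. By \eqref{small} and the discreteness of the values, we have $v(J_n(p))\to\infty$. Here we use that homogeneous functions span a dense subspace of $R$. So the invariant ideal $\bigcap J_n$ vanishes at $p$. Let $\fP$ be a minimal prime over it which vanishes at $p$; it is invariant. An eigenfunction with nonzero eigenvalue lies in $\theta^nR$ for all $n$, hence in $\fP$.

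Consider the Lie ideal $\mathcal K=\{\eta\in R\cL^0;\ \eta R\subset\fP\}$. By Chevalley's lemma, $J_n$ tends to zero in $R/\fP$. By Artin--Rees, long brackets of basis elements lie in $\mathcal K+\fm R\cL^0$. Thus $\fg^0_x$ is nilpotent modulo the image of $\mathcal K$. The point $\fP$ lies outside $\Sigma$, where the isotropy is abelian, so $[\mathcal K,\mathcal K]\subset\fP\cL^0$. Hence $\fg^0_x$ is solvable, and so is $\fg_x$.
\end{proof}

By Remark \ref{flow}, the isotropy of a prepared state at the center of $\nu$ is solvable, and its ideal of nilpotent elements has dimension $q=\dim\fn_x$. Choose a prepared state with $q$ minimal. If $q=0$, Theorem \ref{lu} follows from Lemma \ref{toral}, 4). We assume $q>0$ and look for a contradiction.

\subsection{Normalization by Traces}
Choose members $\theta_1,\dots,\theta_m$ of a homogeneous basis of $\cL^0$ which give a basis of $\fg^0_x/\fn_x$. Since $q>0$, the basis has another member $\partial$. The diagonal characters of $\fg_x^0$ on the tangent space span $(\fg_x^0/\fn_x)^*$. Take $\theta\in\sum k'\theta_j$ on which the distinct nonzero characters have distinct nonzero values. Let $y_i$ be coordinates of $R$ which are eigenfunctions of the semisimple part of $\theta$. For each nonzero eigenvalue $\lambda$, put
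\[
\chi_\lambda(\eta)=\sum_{y_i\text{ of eigenvalue }\lambda}\frac{\partial(\eta y_i)}{\partial y_i}(p).
\]
Its reduction is a positive multiple of the corresponding character. So we can select $m$ eigenvalues for which the matrix $(\chi_\lambda(\theta_j))$ is invertible over $\KK^\circ$. Define $r_j\in\KK^\circ$ by
\begin{equation}\label{trace}
\chi_\lambda(\partial)+\sum_jr_j\chi_\lambda(\theta_j)=0\quad\text{for the selected }\lambda.
\end{equation}

The field $\hat\partial=\partial+\sum r_j\theta_j$ has nonzero class in $\cL^0(p)$, and $\cL^0$ is toral at the $\KK$-point $p$. So either $\hat\partial f(p)\ne0$ for some homogeneous $f\in\cO_x$, or $\hat\partial$ vanishes at $p$ and has a nonzero eigenvalue on $N_p$. Let $c_0<\infty$ be the value of this nonzero element of $\KK$.

\begin{lemma}\label{tsch}
On a smooth $\cA$-equivariant transform, with center $x'$, consider a field
\[
\delta=\Big(\partial+\sum a_j\theta_j\Big)\Big/g,
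\]
where $a_j$ and $g^{\pm1}$ are homogeneous and regular at $\xi$. Assume that $\delta$ is regular and vanishes at $x'$. Assume also that its linear part is nilpotent and generates a solvable Lie algebra with those of the $\theta_j$. Then $v(a_j(p)-r_j)>v(g)$ for all $j$, and $v(g)\le c_0$.
\end{lemma}
\begin{proof}
Define $R',\fP',y',\chi'_\lambda$ on the new model, using the same $\theta$. Let $s$ be the list of new variables and $\sigma$ their product. Let $\Phi$ be the Jacobian matrix of $(y,s)$ with respect to $y'$. Then $\det\Phi$ divides a power of $\sigma$, and $\sigma(p)\ne0$. By Lemma \ref{prime}, modulo $\fP'$ the matrix $\Phi$ is block diagonal according to the eigenvalues. Let $\Delta_\lambda$ be the determinants of the blocks.

For $\eta\in\cL^0$, the Jacobian matrices of $\eta$ in the two coordinate systems satisfy $J\Phi=\Phi J'+\eta\Phi$. Since $\fP'$ is invariant, we get
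\[
\chi_\lambda(\eta)=\chi'_\lambda(\eta)+\frac{\eta\Delta_\lambda}{\Delta_\lambda}(p).
\]
The right side is linear in $\eta$ over the functions regular at $p$, because $\eta y'_i\in\fP'$ for the coordinates $y'_i$ involved.

We claim that the right side has positive value for $\eta=\delta$. For the first term this follows from Lie's theorem. For the second, note that $\delta$ preserves $\fP'$, since a multiple of $\delta$ by a function not vanishing at $p$ lies in $R'\cL^0$. So $\delta$ acts on the normalization of $R'/\fP'$ \cite{Sei2}. It kills $\sigma$, so it preserves the prime divisors of $\Delta_\lambda$, and $\delta\Delta_\lambda/\Delta_\lambda$ is regular there. If this quotient were a unit, all the $\delta^n\Delta_\lambda/\Delta_\lambda$ would be units. But $\delta^n\Delta_\lambda\to0$, by nilpotency. This proves the claim.

By linearity and \eqref{trace}, the sums $\sum_j(a_j(p)-r_j)\chi_\lambda(\theta_j)$ have value greater than $v(g)$. This gives the first assertion.

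Consequently the field
\[
\hat\delta=\delta+\sum_j\frac{r_j-a_j(p)}{g(p)}\,\theta_j
\]
is regular over $\KK^\circ$, and $g(p)\hat\delta$ has the class of $\hat\partial$ at $p$. The elements $\hat\delta f(p)$ lie in $\KK^\circ$. If $\hat\delta$ vanishes at $p$, its eigenvalues also lie in $\KK^\circ$. Hence $v(g)\le c_0$.
\end{proof}

\subsection{End of the Proof of Theorem \ref{lu}}
Let $\Lambda_j$ be the set of elements $a(p)$, where $a\in\cO_\xi$ is homogeneous and $a\theta_j$ has the degree of $\partial$. It is an $L$-subspace of $\KK$ of dimension at most one. The residue characteristic is zero, so the normalized trace extends to a projection $\KK\to\widehat L$ which does not decrease values. Hence $r_j$ has a nearest point in the closure of $\Lambda_j$. We can therefore choose such elements $a_j$ with
\begin{equation}\label{best}
v(a_j(p)-r_j)\ge\min\{c_0+1,\ v(a-r_j)\}\quad\text{for all }a\in\Lambda_j .
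\end{equation}
Let $u\in\cO_x$ be a homogeneous common denominator of the $a_j$ with $v(u)<\infty$. Let $h$ be a power of a homogeneous equation of $\Sigma$ with $v(h)>c_0+v(u)$. Consider the marked system formed by homogeneous generators of $\cA$, with mark $0$, and by
\[
\Big(u\big(\partial+\sum a_j\theta_j\big),1\Big),\qquad(h,1).
\]
Because of the last letter, every admissible center lies in $\Sigma$ and every sequence has length at most $v(h)$. By Theorem \ref{marked}, there is a sequence, with monomial $G$, whose last transform $\cS'$ is not $\infty$-singular. Put
\[
g=G/u,\qquad\delta=\Big(\partial+\sum a_j\theta_j\Big)\Big/g .
\]
By T2 and T1, the sequence extends to an $\cA$-equivariant transformation $X'\to X$ with $X'$ smooth. The field $\delta$ is a local section of $\cL_{X'}$. Lemma \ref{prepare} gives a prepared state $(X'',\cL'',\cA'')$ over $X'$. Let $x''$ be the center of the old valuation $\mu$ on it. By Remark \ref{flow} and the minimality of $q$, the isotropy of $\cL''$ at $x''$ is solvable, and its ideal $\fn''$ of nilpotent elements has dimension at least $q$.

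Let $\cL''^0\subset\cL''$ be the kernel defined by the old functions $f_i$. It has rank $m+q$. It preserves the ideal $\fP''$ of Lemma \ref{prime}, because it equals $\cL^0$ at $\xi$. A nonzero constant combination of the $\theta_j$ has a nonzero eigenvalue at $x$, hence at $x''$. A corresponding eigencoordinate lies in $\fP''$, so its differential annihilates the image of $\cL''^0$ in the tangent space. Thus this combination is not in $\fn''$. Counting dimensions,
\[
\cL''^0(x'')=\langle\theta_1,\dots,\theta_m\rangle\oplus\fn''.
\]
In particular, all of $\cL''^0$ vanishes at $x''$.

The subspace $\fn''$ is defined over the residue field and is stable under the torus. So there are homogeneous $c_j\in\cO_{x''}$ such that $\delta+\sum c_j\theta_j$ is homogeneous and has its class in $\fn''$. By Lemma \ref{tsch},
\[
v(g)\le c_0,\qquad v\big((a_j+gc_j)(p)-r_j\big)>v(g).
\]
Now \eqref{best} gives $v(a_j(p)-r_j)>v(g)$, and hence $v(c_j)>0$. So the class of $\delta$ itself lies in $\fn''$. Also $h/G$ vanishes at $x''$, by the choice of $h$.

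Let $\fm$ be the maximal ideal at $x''$ and $e=\dim\cO_{x''}$. Both $\cA$ and $\cL''=\cL+\cL''^0$ preserve $\fm$. The isotropy of $\cL''$ generates an associative algebra of endomorphisms of $\fm/\fm^2$. Its radical $\mathfrak r$ contains $\delta$, by Lie's theorem. The symmetries generating $\cA$ act on this algebra by derivations, so they preserve $\mathfrak r$. Choose parameters adapted to the filtration $\mathfrak r^i(\fm/\fm^2)$, and give weight $e+i$ to those of level $i$. For this weighting $\cA$ has degree at least $0$, while $\delta$ and $h/G$ have degree at least $1$.

Restrict this valuation to the local ring of $\cS'$. The derivations of that ring have degrees bounded below, so Lemma \ref{words} shows that $\cS'$ is $b$-singular for large $b$. This contradiction proves Theorem \ref{lu}.

\section{Global Reduction of Singularities}\label{s:global}
\subsection{Patching}
We keep the data $U,X_0,\cA_0$ of Section \ref{s:lu}.

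\begin{proposition}\label{patch}
There is an $\cA_0$-equivariant transformation $X\to X_0$, trivial over $U$, such that $X$ is smooth, $D$ has simple normal crossings and every point is good.
\end{proposition}
\begin{proof}
The Zariski--Riemann space of $M$ is quasi-compact. By Theorem \ref{lu} there are finitely many models, with good loci $Y_1,\dots,Y_n$, such that every valuation has its center in some $Y_i$. By T1 we may assume that their divisors have simple normal crossings. Blow up successively the inverse images of all the filtrations which define these models, and apply T1. We get a smooth $\cA_0$-equivariant model $Z$, with simple normal crossings divisor, covered by open sets $Z_i$ with morphisms $Z_i\to Y_i$.

It suffices to make all the points over one $Z_i$ good by an $(\cA_0+\cL_Z)$-equivariant transformation of $Z$, trivial over $U$. Such a transformation preserves good points, so we can treat the indices one after another. By T2 and T1, it is enough to construct it over $Z_i$.

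Write $\phi:\tilde Z_i\to\tilde Y_i$. Let $\cL_Z^+$ and $\cL_Y^+$ be the full inverse images of $\cL_Z$ and $\cL_{Y_i}$ on these varieties, including the torus directions. On $\tilde Z_i\times\tilde Y_i$ consider the toral sheaf
\[
\cG=T_{\tilde Z_i}(-\log D)\boxplus\cL_Y^+
\]
and the graph $\Gamma$ of $\phi$. The graph is transverse to $\cG$ over $U$, where $\phi$ is smooth. Apply Proposition \ref{abtw}. The sequence is torus-equivariant, so its restriction to the strict transforms of $\Gamma$ defines a transformation $Z'_i\to Z_i$, trivial over $U$.

The last strict transform of $\cG$ is toral by Lemma \ref{aligned}. So it induces a toral sheaf on the transverse subvariety $\Gamma'$. This sheaf is tangent to $D$ and defines $T_\cF$ over $U$. By Lemma \ref{toral}, 4), every point of $Z'_i$ is good.

It remains to check equivariance. Corollary \ref{lc}, applied to the components of $D$, gives $d\phi(\cL_Z^+)\subset\phi^*\cL_Y^+$. Hence each local section of $\cL_Z^+$ extends to a section of $\cG$ tangent to $\Gamma$. Each symmetry generating $\cA_0$ acts on both factors, on an \'etale neighbourhood of the graph. In both cases we have a field preserving $\cG$, $\Gamma$ and the divisor. By Proposition \ref{abtw}, it preserves all the centers.
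\end{proof}

\begin{proof}[Proof of Theorem \ref{logmain}]
Apply Proposition \ref{patch} to $\cF_1,\cF_2,\dots$ in turn. For $\cF_{i+1}$, take as $\cA_0$ the toral sheaf already obtained for $\cF_i$. The earlier sheaves remain toral and saturated, by Lemma \ref{toral}, 2) and 4).
\end{proof}

\subsection{Elimination of Negative Discrepancies}
\begin{lemma}\label{saturate}
If $D$ has simple normal crossings and $\cL=\cF\cap T_X(-\log D)$ is toral, then $T_\cF$ is toral. Its isotropy has smaller dimension than that of $\cL$ along the non-invariant components of $D$.
\end{lemma}
\begin{proof}
We remove the components $E=\{u=0\}$ one at a time. Nothing changes if $E$ is invariant. Otherwise the kernel of $\cL|_E\to T_X|_E$ has generic rank one, with a rational generator $\rho$ normalized by $\rho u/u=1$.

Suppose that $\rho$ has a pole along a divisor of $E$. Clearing the pole gives a member $u\eta$ of a basis of $\cL$ at a general point of that divisor, with $\eta u$ vanishing at the point. Its linear part is nilpotent, which is impossible. So $\rho$ is regular, and it lifts to $u\eta\in\cL$ with $\eta u=1$.

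Let $\cL^0$ consist of the fields of $\cL$ killing $u$. Then $\cL=\cO u\eta\oplus\cL^0$, and removing $E$ gives $\cO\eta\oplus\cL^0$. Apply Lemma \ref{toral}, 3) to $u$ and to $1+u$.
\end{proof}

Assume now that $\cT=T_\cF$ is toral. We call \emph{dicritical center} the center on $X$ of a divisor $E$ with $a(E)<0$.

\begin{lemma}\label{radial}
Let $C$ be a dicritical center, and let $m$ be the generic dimension of the isotropy along $C$. Then $C$ is an irreducible component of $\{\dim\fg_x\ge m\}$. Near its generic point, $C$ supports a weighted center which is invariant under all symmetries of $\cF$ and whose exceptional divisor is not invariant.
\end{lemma}
\begin{proof}
By Corollary \ref{lc}, we have $a(E)=\operatorname{length}(\cT\otimes\cO_E/\cL_E)-\epsilon(E)$. So $E$ is not invariant and $\cT\otimes\cO_E=\cL_E$.

Let $e$ be a general geometric point of $E=\{u=0\}$, with image $c\in C$. At $e$ the foliation is regular and transverse to $E$. The isotropy of the pull-back of $\cT$ is spanned by the class $\rho_e\in\fg_c$ of a field $u\partial/\partial u$. Represent $\rho_e$ by a constant combination $\theta$ in an adapted basis at $c$. Its eigenvalues at $e$ are $1,0,\dots,0$. So its semisimple part $S$ equals $u\partial/\partial u$ in suitable formal coordinates. It kills the formal first integrals at $e$, as $\theta$ does. Restricting to $\widehat\cO_c$, we obtain
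\begin{equation}\label{rad}
S=\sum w_iy_i\frac\partial{\partial y_i}\in\widehat\cT_c,\qquad w_i\in\ZZ_{>0},
\end{equation}
where the $y_i$ are equations of $C$. The class of $S$ is $\rho_e$, since $\theta-S$ is nilpotent. As $S$ kills the functions $z_l$ of the adapted basis, it is a combination of the $\theta_j$. So it vanishes wherever the isotropy has dimension $m$. This proves the first assertion, and shows that $C$ is invariant.

Call a class in $\fg_c$ \emph{radial} if it is represented by a field of the form \eqref{rad}. A sum of radial classes is radial. Indeed, given $S_1$ and $S_2$, replace $S_2$ by its component of weight zero for $\ad S_1$. This component lies in $\widehat\cT_c$ and has the same class. It is diagonalizable, being the operator induced by $S_2$ on the graded ring of $S_1$. It commutes with $S_1$, so the sum has the form \eqref{rad}.

The classes $\rho_e$ have integer weights, so they take finitely many values over a general $c$. The sum of these values defines a section $\rho$ of the isotropy over a dense open part of $C$, with radial values. Extend it locally to a section $\theta$ of $\cT$. The eigenvalues of $\theta$ on $I_C/I_C^2$ are constant positive integers. So its generalized eigenspaces on the rings $\cO/I_C^n$ define a filtration by ideals.

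Let $S$ as in \eqref{rad} represent $\rho(c)$. The operator $\ad S$ is zero on $\cT(c)$, so $\widehat\cT_c$ is generated by fields commuting with $S$ and preserves the weighted filtration of $S$. Since $\theta-S\in\fm\widehat\cT_c$, the only eigenvalue of $\theta$ on the graded piece of weight $a$ is $a$. Hence the two filtrations agree. Thus we have an algebraic weighted center, independent of the extension $\theta$.

If $\alpha$ is a symmetry, then $[S,\alpha]\in\widehat\cT_c$ has no component of negative weight, so neither has $\alpha$. Finally, $S$ lifts to an equation of the exceptional divisor times a transverse field. So this divisor is not invariant.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By T1 we may assume that $M$ is smooth. Let $\cA_0\supset T_\cF$ be a symmetry sheaf, and let $U$ be the toral locus of $T_\cF$. Its complement is invariant. Proposition \ref{patch} gives an $\cA_0$-equivariant transformation $\pi:X\to M$, trivial over $U$, with $\cL_X$ toral.

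Every final point $x$ of $M$ lies in $U$; compare \cite[Theorem 1.1]{BS}. Indeed, the inequalities $a(E)\ge-\epsilon(E)$ force $\pi^*T_\cF=\cL_X$ over a neighbourhood of $x$. Suppose that a member $\eta$ of a basis of $T_\cF$ vanishes at a geometric point there, with nilpotent linear part. The weights used at the end of Section \ref{s:lu} give a divisor $E$ with $\eta\in\fm_E\cL_E$. This contradicts Corollary \ref{lc}.

By Lemma \ref{saturate}, the sheaf $T_\cF$ is toral on $X$. By Lemma \ref{radial} there are finitely many dicritical centers. Let $C$ be one with $m$ maximal. It contains no other dicritical center, since both would be components of $\{\dim\fg_x\ge m\}$.

Blow up the weighted center of Lemma \ref{radial}, and extend the blow-up by T2 and T1. We get a smooth $X'\to X$, equivariant for $\cA_0+T_\cF$ and trivial outside $C$, whose exceptional divisor has simple normal crossings. By Lemmas \ref{toral} and \ref{saturate}, the new tangent sheaf is toral, and its isotropy has dimension less than $m$ over the generic point of $C$.

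Discrepancies do not decrease, because the old tangent sheaf lifts. So a dicritical center of $X'$ either dominates $C$ or is the strict transform of another dicritical center of $X$. Hence either the maximum $m$ decreases, or the number of centers attaining it does. After finitely many steps there is no dicritical center. We have not modified any final point, so a), b) and c) hold.

Finally, let an algebraic group $\mathbf G$ act on $M$ and preserve $\cF$. There is a finite subgroup $F$ with $\mathbf G=\mathbf G^\circ F$ \cite{Bri}. Embed $F$ in some $GL_n$. On $(M\times GL_n)/F$, take the foliation induced by the inverse image of $\cF$. Apply the construction above, with $\cA_0$ generated by its tangent sheaf and, \'etale locally, by the Lie algebra of $\mathbf G$. Pull the resulting sequence back to $M\times GL_n$.

Inductively, each filtration lives on a product $X_i\times GL_n$ and is invariant under the vector fields of the second factor. So it comes from $X_i$. There it is stable under $F$ and under the Lie algebra of $\mathbf G$, hence under $\mathbf G$. A point of $X_i$ is final if and only if the points above it are. This is clear for torality. For discrepancies, a divisor over $X_i$ gives one over the product with the same discrepancy, and conversely the center of Lemma \ref{radial} descends in the same way as the filtrations. The resulting $\mathbf G$-equivariant transformation of $M$ satisfies a), b) and c). \qed

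\end{document}
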